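\documentclass[12pt,oneside]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Mod}{\operatorname{Mod}}
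\newcommand{\Heis}{\mathrm{Heis}}
\newcommand{\NH}{\mathrm{NH}}

\begin{document}

\title[A categorification of quantum representations]{2-Representations of $\mathfrak{sl}_2^+$ and a Categorification of Quantum Representations of Mapping Class Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a triangulated category over $\F_2$ to every compact oriented surface with marked boundary. A disc gives the nil affine Hecke algebras, and a boundary sum of surfaces gives the algebra underlying a tensor $2$-product of $2$-representations of $\mathfrak{sl}_2^+$. We prove that the mapping class group acts on this category. For a surface of any genus with one boundary circle, we identify the Grothendieck group with the Heisenberg homology of configuration spaces. The action therefore categorifies Lyubashenko's quantum representations for $\mathfrak{sl}_2$, at all odd levels at once.
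\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background and motivation}

Crane and Frenkel \cite{CF} asked for a four-dimensional theory lying above the three-dimensional TQFTs of quantum $\mathfrak{sl}_2$. One of its basic predictions concerns surfaces. A three-dimensional TQFT gives a vector space for each surface, with a projective action of the mapping class group called a quantum representation. The four-dimensional theory should give a category on which that group acts, and the Grothendieck group should return the quantum representation.

These categories are expected to be glued from $2$-representations by a tensor $2$-product. Rouquier has defined such a product in an $\mathcal A_\infty$ setting. McMillan \cite{McM} found an abelian model for $\mathfrak{sl}_2^+$ when one factor is $\mathcal L(1)$, and Ebert and Rouquier \cite{ER} related that case to Webster's algebras.

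In genus zero much of the prediction has been confirmed. Braid groups act on the categories of Khovanov--Seidel \cite{KS}, Webster \cite{Web} and Dupont--Naisse \cite{DN}, and Webster's algebras have been found in Floer theory over a cylinder \cite{ADLSZ}. In higher genus the model is $\mathfrak{gl}(1|1)$. There Lipshitz, Ozsv\'ath and Thurston \cite{LOT1,LOT2} constructed algebras for surfaces together with mapping class group actions, and Auroux \cite{Aur} interpreted them as Fukaya categories. Manion and Rouquier \cite{MR}, following Douglas and Manolescu \cite{DoM}, showed that these algebras are glued by a tensor $2$-product.

For $\mathfrak{sl}_2$, Hogancamp, Rose and Wedrich \cite{HRW} attach to surfaces dg categories that lift Temperley--Lieb skein modules. To our knowledge, the quantum representations of $\mathfrak{sl}_2$ have not been categorified in positive genus. We do this for the non-semisimple representations of Lyubashenko \cite{Lyu}. We use their homological description by De Renzi and Martel \cite{DM}, which rests on the Heisenberg homology of Blanchet, Palmer and Shaukat \cite{BPS}.

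\subsection{Result}

Let $\Sigma$ be a compact oriented surface with marked intervals on its boundary, and let $\Mod(\Sigma)$ be its mapping class group relative to the boundary. Let $C_n$ be the space of $n$-element subsets of $\Sigma$, and let $C_n^-$ consist of the subsets that meet a marked interval. The \emph{Heisenberg group} $\Heis$ is the quotient of $\pi_1(C_n)$ in which the half twist $\sigma$ is made central. A \emph{formal system} is a set of arcs that cuts $\Sigma$ into discs in a minimal way (\S\ref{sec:arcs}).

\begin{thm*}[Main result]
For every formal system $\cA$ on $\Sigma$ and every $n\geq0$ we define explicitly a graded $\F_2$-algebra $H_n(\cA)$ (Def.~\ref{def:H}), with the following properties.
\begin{itemize}
\item The triangulated category $\cZ_n(\Sigma)=\per H_n(\cA)$ does not depend on $\cA$. It contains an object $T(\gamma)$ for every set $\gamma$ of $n$ disjoint arcs. The group $\Mod(\Sigma)$ acts on it, and $\phi$ sends $T(\gamma)$ to $T(\phi\gamma)$. The action on $\bigoplus_n\cZ_n(\Sigma)$ is faithful (Thm.~\ref{thm:action}).
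\item Each marked interval makes $\bigoplus_nH_n(\cA)$ a $2$-representation of $\mathfrak{sl}_2^+$. The algebra of a boundary sum is the algebra underlying the tensor $2$-product (Thm.~\ref{thm:glue}).
\item If $\Sigma$ has genus $g\geq1$ and a single marked interval, there is a $\Mod(\Sigma)$-equivariant isomorphism (Thm.~\ref{thm:K0})
\[
K_0\bigl(\cZ_n(\Sigma)\bigr)\cong H_n^{BM}\bigl(C_n,C_n^-;\Z[\Heis]\bigr).
\]
\item In that case, let $r\geq3$ be odd and specialize $\Z[\Heis]$ to its Schr\"odinger representation at $\zeta=e^{2\pi i/r}$. The classes of the objects $T(\gamma)$, for all $n$, then span Lyubashenko's representation of $\Mod(\Sigma)$ for the small quantum group $u_\zeta(\mathfrak{sl}_2)$ (Cor.~\ref{cor:quantum}).
\end{itemize}
\end{thm*}

Like \cite{LOT1,MR}, we work over $\F_2$. We construct functors for mapping classes, and not for general three-dimensional cobordisms. The root of unity enters only when the Grothendieck group is specialized.

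\subsection{Technique}

The algebra $H_n(\cA)$ has a basis of diagrams, in which $n$ strands run along the boundary of $\Sigma$ and carry dots. The difficulty is to change $\cA$. A new arc should be the cone of a map between two old ones. But dots are not chain maps on iterated cones, and this is the homotopical obstacle described in \cite[\S1.4]{McM}.

We do not write down the homotopies. We first treat the algebra $N(\cA)$ of diagrams without dots. It deforms to the $n$-th symmetric power of the Fukaya category of $\Sigma$, and this lets us compute morphisms between iterated cones. We then prove that there is exactly one nontrivial way to add dots to $N(\cA)$. So the endomorphism algebra of the new generator is forced to be $H_n(\cA')$. The relations of the mapping class group come down to one use of the octahedral axiom.

\subsection{Explanation}

For $\mathfrak{gl}(1|1)$, the smoothing of a crossing is its differential. For $\mathfrak{sl}_2$ there is no differential, and the smoothing is the correction that appears when a dot slides through the crossing. Parallel copies of an arc then split into divided powers. This lifts the decomposition of a cube in $C_n$ into simplices.

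In positive genus, $\sigma^2$ is a commutator in $\Heis$. So the variable $q=-\sigma$ cannot come from a grading by $\Z$, and the categories must be graded by a noncommutative group, as in \cite{LOT1}. The Schr\"odinger representation of that group supplies the Cartan part of the quantum group.

\subsection{Outline summary}
\begin{itemize}
\item In \S2 we fix conventions and recall the case of one strand.
\item In \S3 we define $H_n(\cA)$ and prove its uniqueness property.
\item In \S4 we construct the mapping class group action.
\item In \S5 we construct the $2$-representations and prove the gluing formula.
\item In \S6 we compute the Grothendieck group.
\end{itemize}

\section{Background structures}

Let $\F=\F_2$. Morphisms are composed from left to right, like paths. We do not distinguish a linear category from the corresponding algebra with local units.

\subsection{Nil affine Hecke algebras}

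The algebra $\NH_m$ is generated by commuting elements $x_1,\dots,x_m$ and elements $\tau_1,\dots,\tau_{m-1}$. The $\tau_i$ satisfy the braid relations, and
\[
\tau_i^2=0,\qquad x_i\tau_i+\tau_ix_{i+1}=1=x_{i+1}\tau_i+\tau_ix_i,\qquad x_j\tau_i=\tau_ix_j\quad(j\neq i,i+1).
\]
It is a matrix algebra of size $m!$ over the symmetric polynomials \cite[Prop.~3.4]{Rou}. As a graded module over itself it is a sum of shifts of one indecomposable module, with multiplicity
\[
[m]!=\sum_{w\in S_m}q^{\ell(w)},
\]
where $q$ is the shift by the degree of $\tau_i$. As in \cite{McM}, a \emph{$2$-representation} of $\mathfrak{sl}_2^+$ on an algebra is a bimodule $E$ with maps $x\in\End(E)$ and $\tau\in\End(E^2)$ that generate an action of $\NH_m$ on each tensor power $E^m$.

\subsection{Surfaces and arcs}\label{sec:arcs}

A \emph{marked surface} is a compact connected oriented surface $\Sigma$ with nonempty boundary and finitely many disjoint \emph{marked intervals} in $\partial\Sigma$, at least one on each boundary circle. The complementary intervals are the \emph{stops}. We exclude the disc with one stop. An \emph{arc} is an embedded interval that has its ends on marked intervals and is not isotopic into one of them.

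A \emph{system} is a set of disjoint, pairwise non-isotopic arcs that cuts $\Sigma$ into discs, each with at most one stop. It is \emph{formal} if each disc has exactly one stop. Every system contains a formal one: delete the arcs dual to a spanning forest with one stop in each tree. A maximal system is a \emph{triangulation}. Its discs without stops are \emph{triangles}, with three arcs as sides and three pieces of marked intervals as corners.

\begin{thm}[{\cite{Hat}, \cite[\S3]{FST}}]\label{thm:flips}
Any two triangulations that contain given disjoint arcs are related by flips of the other arcs. The fundamental group of the graph of triangulations and flips is generated by conjugates of cycles of length $4$ and $5$, and the triangulations in each such cycle contain a common system.
\end{thm}

Let $\cA$ be a formal system inside a triangulation $\cT$. Give the arcs of $\cA$ \emph{weight} $1$. Any other arc $\varepsilon\in\cT$ lies in one of the discs cut out by $\cA$, and separates from it a part without a stop. The weight of $\varepsilon$ is the number of sides of this part that belong to $\cA$. The triangle next to $\varepsilon$ in this part has two other sides, both of smaller weight.

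A \emph{chord} of a system $\cB$ is a path in a marked interval from one end of an arc to another, keeping $\Sigma$ on its right. We add one \emph{constant} chord for each arc. The chords are a basis of a category $A(\cB)$ whose objects are the arcs. Constant chords are the identities. Two nonconstant chords compose by concatenation if the first ends at the point where the second starts, and to zero otherwise. A nonconstant chord is \emph{elementary} if it joins consecutive ends. Each corner of a triangle is an elementary chord. We use two facts.
\begin{itemize}
\item An elementary chord joins two different arcs, and different chords between two given arcs are not homotopic relative to those arcs.
\item If $\cA$ is formal, then $\Sigma$ is homotopy equivalent to the graph $Q(\cA)$ whose vertices are the arcs and whose edges are the elementary chords.
\end{itemize}

A \emph{multi-arc} is a set of $n$ disjoint arcs, up to isotopy, with parallel arcs allowed. It is \emph{on} $\cB$ if each of its arcs is isotopic to a member of $\cB$.

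\subsection{Grading groups}\label{sec:groups}

Let $X_n$ be the space of $n$-element subsets of $\Sigma$ with an unoriented tangent direction at each point. We take the base point in a collar of a stop, and we take diffeomorphisms to be the identity on a collar of $\partial\Sigma$.

Suppose $n\geq2$. Let $\sigma\in\pi_1(X_n)$ exchange two nearby points clockwise, keeping their directions parallel. Let $h$ rotate one direction by half a turn. A chord gives a path in $X_1$ along which the direction is transverse to the boundary. Following the sides and corners of a triangle rotates the direction by half a turn, and we choose the sense of $h$ to agree with this loop.

Call a loop in $X_n$ \emph{inessential} if each point returns to itself along a null-homotopic loop of $\Sigma$. Each point then has a rotation number. Each pair of points has a \emph{linking number}, the intersection number of a null-homotopy in $\Sigma\times\Sigma$ with the diagonal. It is well defined because $\pi_2(\Sigma)=0$, and we normalize it to be $1$ on $\sigma^2$.

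\begin{defn}
Let $\Pi$ be the quotient of $\pi_1(X_n)$ by the inessential loops whose total rotation number and total linking number are both zero. Let $G$ be the quotient of $\Pi$ in which $\sigma$ is made central.
\end{defn}

The elements $\sigma^2$ and $h$ generate a central subgroup $\Z^2\subset\Pi$, with quotient $\pi_1(\Sigma)\wr S_n$. By general position, an inessential loop in $C_n$ is a product of conjugates of $\sigma^{\pm2}$. Hence $G/\langle h\rangle=\Heis$.

For a surface with one boundary circle, $\Heis$ is a central extension of $H_1(\Sigma)$ by the infinite cyclic group $\langle\sigma\rangle$, and is independent of $n$ \cite{BPS}. Every $\Sigma$ embeds in such a surface, so $\sigma$ always has infinite order in $G$. There is a homomorphism $G\to H_1(\Sigma)$ that kills $\sigma$ and $h$. Total rotation relative to a line field on $\Sigma$ gives a homomorphism $\mu:G\to\Z$ with $\mu(h)=1$ and $\mu(\sigma)=0$.

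For $n\leq1$ we use the group $G$ of the case $n=2$, parking the missing points next to a stop, and we put $\Pi=\pi_1(X_n)$. The arguments below then apply with everything about crossings and linking numbers omitted.

A multi-arc determines a contractible subset of $X_n$, by taking one point on each arc with its tangent direction. We always equip it with a path from the base point, called a \emph{tether}. Paths between multi-arcs then have degrees in $\Pi$ and in $G$. Changing a tether is a grading shift.

\subsection{Graded dg categories}

In a dg category graded by $\Pi$ or $G$, the differential has degree $h$, and the translation $[1]$ is the grading shift by $h$. A choice of $\mu$ turns this into an ordinary dg category with an extra grading by $\ker\mu$. A morphism is \emph{neutral} if its degree is the identity. Isomorphisms and exact triangles are always understood to be neutral.

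We write $\Tw$ for the dg category of finite one-sided twisted complexes of shifted objects, and $\per$ for the triangulated category of perfect graded dg modules \cite{Kel}. The case of one strand is due to Haiden, Katzarkov and Kontsevich.

\begin{thm}[{\cite[\S\S3--4]{HKK}}]\label{thm:HKK}
Let $\cA$ be formal. Each arc $\alpha$ gives an object $t(\alpha)\in\Tw A(\cA)$, which determines $\alpha$ up to isotopy and equals $\alpha$ if $\alpha\in\cA$. For every triangulation $\cT$, the cohomology category of the objects $t(\alpha)$, $\alpha\in\cT$, is $A(\cT)$. The three corners of each triangle form an exact triangle.
\end{thm}

In \cite{HKK} the grading is by $\Z$. The operations there count immersed polygons, so they are also homogeneous for the grading by $\pi_1(X_1)$.

\section{Surface algebra}

\subsection{Diagrams}

\subsubsection{A flat model}

Let $\cB$ be a system. For each marked interval take a half-plane $\{(t,y):y>0\}$. On its boundary choose disjoint open segments, one for each end of an arc, in order. Glue the two segments of each arc, taken of equal length, by a rotation through $180^\circ$. The resulting surface $\Omega$ is identified with the interior of a regular neighborhood of the arcs and marked intervals in $\Sigma$. The marked intervals lie at $y=\infty$.

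The vertical lines through the segment of $\alpha$ fill the \emph{band} of $\alpha$. We represent a multi-arc on $\cB$ by $n$ distinct vertical lines in the bands, and call them its \emph{lines}. The shear
\[
\psi_s(t,y)=(t+sy,y)
\]
is compatible with the gluing and defines a flow on $\Omega$. Let $\ell$ and $\ell'$ be lines in the bands of $\alpha$ and $\alpha'$. The points of $\ell$ that $\psi_1$ carries to $\ell'$ correspond bijectively to the chords from $\alpha$ to $\alpha'$. The constant chord gives the trajectory that stays in its band.

\begin{defn}
A \emph{diagram} $D:\gamma\to\gamma'$ between multi-arcs on $\cB$ is a bijection between their lines, with a chord for each matched pair. Its \emph{strands} are the corresponding trajectories for $0\leq s\leq1$.
\end{defn}

The strands start at distinct points, so they never collide. With vertical directions they form a path in $X_n$, whose degree we write $|D|$. Moving the lines or resizing the segments changes this path by a homotopy. For the same reason, it is unaffected by deleting unused arcs from $\cB$. By \S\ref{sec:arcs}:
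\begin{equation}\label{eq:distinct}
\text{different diagrams $\gamma\to\gamma'$ have different degrees in $\pi_1(\Sigma)\wr S_n$.}
\end{equation}

Given $D:\gamma\to\gamma'$ and $D':\gamma'\to\gamma''$, let $D*D'$ be obtained by composing chords strand by strand. It is undefined if one of the composites is zero. When it is defined, following $D$, then $D'$, and then $D*D'$ backwards gives an inessential loop without rotation. Call its linking numbers $\kappa_{ij}(D,D')$ the \emph{defects}, and let $\kappa(D,D')$ be their sum over pairs of strands. Then
\[
|D|\,|D'|=\sigma^{2\kappa(D,D')}|D*D'|.
\]
Linking numbers are additive, so each $\kappa_{ij}$ satisfies the $2$-cocycle identity.

\subsubsection{Words}

There are two kinds of \emph{elementary} diagram. A \emph{crossing} $\chi$ exchanges two adjacent lines in a band. A \emph{step} $c$ moves the last line over one segment along an elementary chord, to become the first line over the next segment. All other lines stay fixed. A crossing has degree $\sigma$ in $G$, and $\kappa(\chi,\chi)=1$.

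Choose consecutive segments to be adjacent, and call their common endpoint a \emph{junction}. An \emph{event} of a diagram occurs when a strand passes over a junction, or when two strands lie on the same vertical line. For generic positions of the lines, the events occur at different times.

Cutting the strands at a time with no event gives a factorization $D=D'*D''$ with all defects zero. Indeed, a piece of a trajectory becomes a trajectory of duration $1$ when $y$ is rescaled. Cutting between all events writes $D$ as a product of elementary diagrams without defects. We call this a \emph{word} of $D$.

\begin{lem}\label{lem:first}
Let $D$ be a diagram.
\begin{enumerate}
\item Suppose the strand that starts on the outermost line on one side of a band leaves the band by that side. Then $D$ has a word that starts with this step. In particular, if $c$ is a step and $c*D$ is defined, its defects are zero.
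\item Let $\chi$ be a crossing at the source of $D$. Then one of $D$ and $\chi*D$ has a word that starts with $\chi$.
\end{enumerate}
The same statements hold at the target. Moreover $\kappa(D,D')\geq0$ whenever it is defined.
\end{lem}

\begin{proof}
For (1), move the line close to the side of the band. The time of the step tends to zero, and the times of the other events do not.

For (2), move the two lines close together. Their strands end on different lines, so their limiting velocities differ. In one of $D$ and $\chi*D$ they approach each other, and the time of their crossing tends to zero.

Reversing time gives the statements at the target. By (1), (2) and $\kappa(\chi,\chi)=1$, we have $\kappa(e,D')\in\{0,1\}$ for elementary $e$. The last claim follows from the cocycle identity, applied to a word of $D$.
\end{proof}

\begin{defn}
Let $N_u(\cB)$ be the $\F[u]$-linear category whose objects are the multi-arcs on $\cB$, with the diagrams as a basis of morphisms, and with
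\[
D\cdot D'=u^{\kappa(D,D')}\,D*D'.
\]
The product is zero if $D*D'$ is undefined. It is graded by $\Pi$, with $u$ in degree $\sigma^2$. Put $N(\cB)=N_u(\cB)/(u)$.
\end{defn}

\subsection{The algebra $H_n(\cA)$}

Let $\cA$ be formal. Attach a variable $x_i$, called a \emph{dot}, to each line of each multi-arc. Let $R$ be the category whose morphisms are combinations of diagrams with coefficients in $\F(x_1,\dots,x_n)$. Dots slide freely along strands, and diagrams multiply by
\[
D\cdot D'=\prod_{i<j}(x_i+x_j)^{-2\kappa_{ij}(D,D')}\;D*D'.
\]
This is associative by the cocycle identity. For a crossing $\chi$ of lines $i$ and $j$, put
\[
\tau=\chi+\frac1{x_i+x_j}.
\]
Then $\tau^2=0$. For $k\neq i,j$, for any line $l$ and for any step $c$, we have
\begin{equation}\label{eq:dots}
x_i\tau+\tau x_j=1=x_j\tau+\tau x_i,\qquad x_k\tau=\tau x_k,\qquad x_lc=cx_l.
\end{equation}
Let $[D]\in R$ be obtained from a word of $D$ by replacing each $\chi$ with $\tau$.

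\begin{prop}\label{prop:basis}
The element $[D]$ does not depend on the word. The map $D\mapsto[D]$ is a functor $N(\cA)\to R$, and the $[D]$ form a basis of $R$ over the rational functions.
\end{prop}

\begin{proof}
At a fixed time, the horizontal positions of the strands depend submersively on the positions of the lines. So along a generic path of positions, at most two independent event conditions hold at any one time. The word can therefore change only in the following four ways. In each case the two subwords are equal in $R$ before the substitution, since they are words of the same diagram.
\begin{itemize}
\item Two unrelated events exchange their order. They involve different strands, so they still commute after the substitution.
\item Three strands meet on a vertical line. The two elements $(x_i+x_j)\chi$ involved are involutions that satisfy the braid relation and permute the dots. The two elements $\tau$ are the associated divided differences, so they satisfy the braid relation.
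\item Two strands pass over the same junction. Then $\chi cc$ changes to $cc\chi$. The symmetric function $(x_i+x_j)^{-1}$ commutes with $cc$, so $\tau cc=cc\tau$.
\item One strand enters a band by a step $c$ while another leaves on the same side by a step $c'$. Then $c'c$ changes to $c\chi c'$. The two chords meet the arc at different ends, so deleting $\chi$ from $c\chi c'$ gives zero. Hence $c\tau c'=c\chi c'=c'c$.
\end{itemize}
This proves the first claim.

For the second, it is enough to show that $[e][D]=[e\cdot D]$ for elementary $e$, where $e\cdot D$ is computed in $N(\cA)$. If $e\cdot D\neq0$, then it has a word starting with $e$ by Lemma \ref{lem:first}. If $\chi\cdot D=0$, then $D$ has a word starting with $\chi$, and we use $\tau^2=0$. If $c\cdot D=0$, then the strand that arrives by $c$ leaves its band on the same side. So $D$ has a word starting with a step $c'$ for which $cc'=0$.

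For the third, fix generic positions for source and target. Define the energy of a diagram to be the sum of the squared speeds of its strands. When we expand $[D]$, we get $D$ and terms in which some crossings are smoothed. Such a term is zero, or is a multiple of the diagram obtained by straightening the broken strands. By the Cauchy--Schwarz inequality, that diagram has strictly smaller energy. So the change from the $D$ to the $[D]$ is unitriangular.
\end{proof}

\begin{defn}\label{def:H}
Let $H_n(\cA)\subset R$ be the subalgebra generated by the identities, the dots, the steps and the elements $\tau$. It is graded by $G$, with dots in degree $\sigma^{-1}$. We omit $n$ from the notation until \S5.
\end{defn}

By \eqref{eq:dots} and Proposition \ref{prop:basis}, the products of an element $[D]$ with a monomial in the dots form a basis of $H(\cA)$. We identify $N(\cA)$ with the span of the $[D]$. Then $H(\cA)$ is obtained from $N(\cA)$ by adjoining commuting dots subject to \eqref{eq:dots}. For the disc with two stops there is one arc and there are no steps, so $H_n(\cA)=\NH_n$.

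\subsection{Uniqueness of the dots}

Let $\cN$ be a $\Pi$-graded dg category. Through $\Pi\to S_n$, its homogeneous morphisms permute the variables $x_1,\dots,x_n$. Let $\cN[x]$ be the resulting crossed product of $\cN$ with $\F[x_1,\dots,x_n]$. We grade it by $G$, with $x_i$ closed of degree $\sigma^{-1}$.

\begin{defn}
A \emph{dotted category} is a $G$-graded dg category $\cH$ together with:
\begin{itemize}
\item an exhaustive multiplicative filtration $F_0\subset F_1\subset\cdots$ by graded subcomplexes,
\item a refinement to $\Pi$ of the grading of its \emph{dotless part} $\cN=F_0$,
\item an isomorphism $\gr\cH\cong\cN[x]$ that is the identity on $\cN$ and matches the filtration degree with the polynomial degree.
\end{itemize}
A \emph{dotted functor} is a dg functor that preserves these data.
\end{defn}

The filtration by polynomial degree makes $H(\cA)$ a dotted category with zero differential.

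\begin{lem}\label{lem:degree}
Let $e:\gamma\to\gamma'$ be an identity or a step on a formal system $\cA$. If a diagram $D:\gamma\to\gamma'$ has degree $|e|\sigma^k$ in $G$, then $k\geq0$. If $k=0$, then $D=e$.
\end{lem}

\begin{proof}
The chords of a diagram add up to a $1$-chain in $Q(\cA)$ with nonnegative coefficients. The chains of $D$ and $e$ differ by a cycle that vanishes in $H_1(\Sigma)=H_1(Q(\cA))$, so they are equal. A word of $D$ thus consists of crossings, together with one letter $e$ if $e$ is a step. Since $\sigma$ has infinite order, $k$ is the number of crossings.
\end{proof}

\begin{prop}\label{prop:unique}
Let $\cH$ be a dotted category with zero differential and dotless part $N(\cA)$, where $\cA$ is formal. Then each $x_i\in\gr\cH$ has a unique homogeneous lift to $F_1$. These lifts identify $\cH$ with $N(\cA)[x]$ or with $H(\cA)$.
\end{prop}

\begin{proof}
We apply Lemma \ref{lem:degree} several times. There is no dotless endomorphism of degree $\sigma^{-1}$ or $\sigma^{-2}$. So the lifts $x_i$ are unique. Their commutators lie in $F_1$ and have degree $\sigma^{-2}$, so they vanish. For a step $c$, the element $x_lc+cx_l$ is dotless of degree $|c|\sigma^{-1}$, so it vanishes too.

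Let $\tau\in N(\cA)$ be a crossing of lines $i$ and $j$. There are scalars such that
\[
x_i\tau=\tau x_j+\lambda_i,\qquad x_j\tau=\tau x_i+\lambda_j,\qquad x_k\tau=\tau x_k+\lambda_k\quad(k\neq i,j).
\]
Expanding $x_ix_k\tau=x_kx_i\tau$ gives $\lambda_k(x_i+x_j)=0$. Expanding $x_ix_j\tau=x_jx_i\tau$ gives $(\lambda_i+\lambda_j)(x_i+x_j)=0$. So $\lambda_k=0$ and $\lambda_i=\lambda_j$. Call this common value $\lambda(\tau)$.

We show that $\lambda$ is constant. Suppose a diagram $D$ carries the two lines of $\tau$ to those of a crossing $\tau'$, and $\tau D=D\tau'\neq0$. Moving $x_i$ through both sides gives
\[
\bigl(\lambda(\tau)+\lambda(\tau')\bigr)D\in\tau N(\cA)+N(\cA)\tau'.
\]
The right side is spanned by diagrams that are killed by $\tau$ on the left or by $\tau'$ on the right. The diagram $D$ is not one of them, so $\lambda(\tau)=\lambda(\tau')$.

This applies when $D$ is a step of a third line, when a third line crosses both lines of the pair, and when the two lines take the same step one after the other. Since $Q(\cA)$ is connected, these moves and their reverses connect any two crossings.

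The products of diagrams and monomials form a basis of $\cH$, and the relations we have found determine the multiplication. We get $N(\cA)[x]$ if $\lambda=0$ and $H(\cA)$ if $\lambda=1$.
\end{proof}

\section{Mapping class group action}

\subsection{Objects for a triangulation}

Let $\cT$ be a triangulation. Consider a triangle with sides $\alpha,\beta,\varepsilon$ and corners $a:\alpha\to\beta$, $b:\beta\to\varepsilon$, $c:\varepsilon\to\alpha$. Let $\delta$ be a multi-arc on $\cT$ with $n-1$ lines. Write $\alpha\delta$ for the result of adding a line to the band of $\alpha$ on the side of the triangle, and similarly for the other two sides. The corners give steps
\begin{equation}\label{eq:triangle}
\alpha\delta\xrightarrow{\ a\ }\beta\delta\xrightarrow{\ b\ }\varepsilon\delta\xrightarrow{\ c\ }\alpha\delta[1].
\end{equation}
We transport tethers so that $a$ and $b$ are neutral. No line of $\delta$ meets the triangle, so $|a||b||c|=h$, and the third arrow is neutral as well.

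\begin{defn}
Let $\cA$ be formal. A \emph{realization} of $\cT$ in $\Tw N(\cA)$ is a family of objects $T(\gamma)$, indexed by the multi-arcs on $\cT$, such that:
\begin{itemize}
\item their cohomology category is $N(\cT)$,
\item in every instance of \eqref{eq:triangle}, $T(\varepsilon\delta)$ is a cone of $a:T(\alpha\delta)\to T(\beta\delta)$.
\end{itemize}
\end{defn}

\begin{lem}\label{lem:real}
Let $\cA'\subset\cT$ be formal. Every object of a realization is an iterated cone of the objects on $\cA'$. If two realizations have isomorphic objects on $\cA'$, then all their corresponding objects are isomorphic.
\end{lem}

\begin{proof}
Use induction on the total weight relative to $\cA'$. A multi-arc that is not on $\cA'$ has the form $\varepsilon\delta$, where $\alpha\delta$ and $\beta\delta$ have smaller weight. By \eqref{eq:distinct}, $a$ is the only nonzero neutral morphism between them. So its cone is determined.
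\end{proof}

\begin{prop}\label{prop:exist}
Let $\cA\subset\cT$ be formal. There is a realization $T^{\cT}_{\cA}$ of $\cT$ in $\Tw N(\cA)$ with $T^\cT_\cA(\gamma)=\gamma$ for $\gamma$ on $\cA$.
\end{prop}

\begin{proof}
We work in $\Tw N_u(\cA)$. Setting $u=1$ in $N_u(\cA)$ gives a category equivalent to $A(\cA)^{\otimes n}\rtimes S_n$, graded by $\Pi/\langle\sigma^2\rangle$. This operation is exact on graded $\F[u]$-modules, so it commutes with cohomology. For a multi-arc $\gamma$ on $\cT$, let $t(\gamma)$ be the tensor product of the objects $t(\alpha)$ over its lines. By Theorem \ref{thm:HKK} and the K\"unneth formula, $H^*\Hom(t(\gamma),t(\gamma'))$ has the diagrams on $\cT$ as a basis, with product $*$.

Consider families of objects $X\in\Tw N_u(\cA)$, each with a label $\gamma$ and a homotopy equivalence $X|_{u=1}\simeq t(\gamma)$. Labels may repeat. Call a pair $(X,Y)$ \emph{good} if $H^*\Hom(X,Y)$ is free over $\F[u]$, with one basis element $e_D$ of degree $|D|$ for each diagram $D$ between the labels. Call a family good if all its pairs are good.

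In a good pair, $e_D$ specializes to $D$ by \eqref{eq:distinct}. In a free module, two homogeneous elements of the same degree are equal if they agree at $u=1$. Therefore
\begin{equation}\label{eq:good}
e_De_{D'}=u^{\kappa(D,D')}e_{D*D'}
\end{equation}
whenever the three pairs involved are good.

The multi-arcs on $\cA$ form a good family. Suppose that a good family contains $X$ and $Y$, with labels $\alpha\delta$ and $\beta\delta$. Let $Z$ be a cone of $e_a$. By Theorem \ref{thm:HKK} we may label it by $\varepsilon\delta$. We claim that the family remains good when $Z$ is added.

Let $V$ be an object such that $(X,V)$ and $(Y,V)$ are good. There is a long exact sequence
\[
H^*\Hom(X[1],V)\to H^*\Hom(Z,V)\to H^*\Hom(Y,V)\xrightarrow{\ e_a\ }H^*\Hom(X,V).
\]
By \eqref{eq:good} and Lemma \ref{lem:first}(1), the last map sends $e_D$ to $e_{a*D}$ if $a*D$ is defined, and to zero otherwise. No power of $u$ appears, so its kernel and cokernel are free.

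A chord that starts on $\beta$ fails to compose with $a$ exactly when it begins with $b$. The same holds at the other two sides. So the kernel has the basis $e_{b*D'}$, and the cokernel has as a basis the $e_D$ for which $c*D$ is defined. Each diagram $D'$ that starts at $\varepsilon\delta$ satisfies exactly one of two conditions: $b*D'$ is defined, or $D'=c*D$ for a unique $D$. Products with the steps $b$ and $c$ have no defect, so the corresponding basis element of $H^*\Hom(Z,V)$ has degree $|D'|$. Thus $(Z,V)$ is good.

The same argument at the target shows that $(V,Z)$ is good for $V$ in the family. In particular $(X,Z)$ and $(Y,Z)$ are good, and taking $V=Z$ shows that $(Z,Z)$ is good. This proves the claim.

By induction on weight we obtain a good family in which every label occurs. Two objects of a good family with the same label are isomorphic, by \eqref{eq:good} for the identity diagram. So the claim also shows that the object labeled $\varepsilon\delta$ is a cone of $e_a$ in every instance of \eqref{eq:triangle}. Now set $u=0$. This commutes with cohomology, because the complexes and their cohomology are free over $\F[u]$.
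\end{proof}

\subsection{Derived equivalence}

Let $\cH$ be a dotted category with dotless part $\cN$. Let $\Tw_0\cH$ have the objects of $\Tw\cN$, with morphisms computed over $\cH$. It is a dotted category with dotless part $\Tw\cN$, and it has the same perfect modules as $\cH$.

A \emph{dotted equivalence} is a zigzag of dotted functors that are quasi-equivalences on dotless parts. Such functors are quasi-isomorphisms on every step of the filtration. So a dotted equivalence induces an equivalence on perfect modules, given by a dg bimodule.

\begin{prop}\label{prop:equiv}
Let $\cA,\cA'\subset\cT$ be formal. There is a dotted equivalence
\[
\Psi^{\cT}_{\cA',\cA}:\Tw_0H(\cA')\longrightarrow\Tw_0H(\cA)
\]
that sends $T^\cT_{\cA'}(\gamma)$ to $T^\cT_\cA(\gamma)$ for every $\gamma$ on $\cT$.
\end{prop}

\begin{proof}
Let $\cE\subset\Tw_0H(\cA)$ be the full subcategory on the objects $T^\cT_\cA(\gamma)$ with $\gamma$ on $\cA'$. By Proposition \ref{prop:exist}, the cohomology of $\gr\cE$ is $N(\cA')[x]$.

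The flat model of $\cA'$ is homotopy equivalent to $\Sigma$, so its vertical line field defines a homomorphism $\mu:G\to\Z$. Adjust the tethers by powers of $h$ so that $N(\cA')[x]$ lies in $\mu$-degree zero. By induction on $k$, the cohomology of $F_k\cE$ then lies in $\mu$-degree zero. Hence both cohomology and the truncation $\cE^{\leq0}$ with respect to $\mu$ commute with $\gr$. We obtain dotted quasi-isomorphisms
\[
H^*\cE\longleftarrow\cE^{\leq0}\longrightarrow\cE.
\]
By Lemma \ref{lem:real}, the objects of $\cE$ generate $\Tw N(\cA)$ under shifts and cones. So $\Tw_0H^*\cE$ is dotted equivalent to $\Tw_0H(\cA)$.

By Proposition \ref{prop:unique}, $H^*\cE$ is $H(\cA')$ or $N(\cA')[x]$. These agree if $n\leq1$. Suppose that $n\geq2$ and the second case holds. Every object of $\Tw_0(N(\cA')[x])$ has closed lifts of the $x_i$ that slide freely through dotless morphisms. The equivalence gives lifts with the same property in $H(\cA)$. Lifts in $H(\cA)$ are unique, so this contradicts \eqref{eq:dots}. Thus $H^*\cE=H(\cA')$.

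The equivalence carries $T^\cT_{\cA'}$ to a realization that agrees with $T^\cT_\cA$ on $\cA'$. Lemma \ref{lem:real} finishes the proof.
\end{proof}

\begin{lem}\label{lem:rigid}
Suppose that two dotted equivalences $\Tw_0H(\cA')\to\Tw_0H(\cA)$ send each multi-arc on $\cA'$ to objects that are homotopy equivalent in $\Tw N(\cA)$. Then their bimodules are isomorphic in the derived category, by a unique isomorphism.
\end{lem}

\begin{proof}
Composing one with the inverse of the other, we may assume that $\cA=\cA'$ and that one of them is the identity. The other then induces a dotted automorphism of $H(\cA)$ that fixes the objects. It fixes every diagram, by \eqref{eq:distinct} and because the field is $\F_2$. It fixes the dots, because their lifts are unique. So the cohomology of its bimodule is the diagonal bimodule. This lies in a single $\mu$-degree for the vertical line field of $\cA$. Truncation shows that the bimodule is isomorphic to the diagonal.

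An automorphism of the diagonal is a neutral central unit. By the proof of Lemma \ref{lem:degree}, the endomorphisms of a multi-arc with degree in $\langle\sigma\rangle$ form a tensor product of nil affine Hecke algebras. Its only neutral central unit is $1$.
\end{proof}

\subsection{Flips}

\begin{lem}\label{lem:flip}
Let $\cT$ and $\cT'$ differ by a flip, and let $\cA\subset\cT\cap\cT'$ be formal. Then $T^\cT_\cA(\gamma)\simeq T^{\cT'}_\cA(\gamma)$ in $\Tw N(\cA)$ for every $\gamma$ on $\cT\cap\cT'$.
\end{lem}

\begin{proof}
Use induction on weight. If $\gamma$ is not on $\cA$, choose one of its arcs outside $\cA$. Consider the region of $\cT\cap\cT'$ next to that arc, on the side away from the stop. If this region is a triangle, we argue as in Lemma \ref{lem:real}.

Otherwise it is the quadrilateral of the flip. Call its sides $\alpha_1,\dots,\alpha_4$ in the order of the chords, with $\gamma=\alpha_4\delta$. By symmetry we may assume that the diagonal $\varepsilon\in\cT$ cuts off $\alpha_1,\alpha_2$, and that $\varepsilon'\in\cT'$ cuts off $\alpha_2,\alpha_3$. Put
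\[
X_i=T^\cT_\cA(\alpha_i\delta),\qquad Y=T^\cT_\cA(\varepsilon\delta),\qquad Y'=T^{\cT'}_\cA(\varepsilon'\delta).
\]
By induction, $X_1,X_2,X_3$ also belong to the second realization.

The step $X_2\to Y$ has cone $X_1[1]$, and the step $Y\to X_3$ has cone $X_4$. Their composite is nonzero by Lemma \ref{lem:first}. It is therefore the step $X_2\to X_3$ of $\cT'$, whose cone is $Y'$. The octahedral axiom gives an exact triangle
\[
X_1[1]\longrightarrow Y'\longrightarrow X_4\longrightarrow X_1[2].
\]
The neutral endomorphisms of $X_4$ are scalars, so $X_4$ is indecomposable and the first arrow is nonzero. In $\cT'$, the corners $\alpha_1\to\alpha_2$ and $\alpha_3\to\alpha_4$ both factor through $\varepsilon'$. So the steps $\alpha_1\delta[1]\to\varepsilon'\delta\to\alpha_4\delta$ are neutral for our tethers. By \eqref{eq:distinct} the first arrow is the first of these steps, and its cone is $T^{\cT'}_\cA(\alpha_4\delta)$.
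\end{proof}

\subsection{Definition of $\cZ_n(\Sigma)$}

\begin{thm}\label{thm:action}
The categories $\per H_n(\cA)$, for all formal systems $\cA$, are canonically equivalent to one category $\cZ_n(\Sigma)$. Every multi-arc $\gamma$ determines an object $T(\gamma)$ of it. The group $\Mod(\Sigma)$ acts by exact equivalences $\Phi_\phi$, with coherent composition isomorphisms, and $\Phi_\phi T(\gamma)\cong T(\phi\gamma)$. The action on $\bigoplus_n\cZ_n(\Sigma)$ is faithful.
\end{thm}

Here $\phi$ also acts on tethers. So $\Phi_\phi$ carries the grading shift by $g\in G$ to the shift by $\phi_*(g)$.

\begin{proof}
Fix $\cT$. By Proposition \ref{prop:equiv} and Lemma \ref{lem:rigid}, the equivalences $\Psi^\cT_{\cA',\cA}$ compose transitively. They identify the categories $\per H(\cA)$, $\cA\subset\cT$, with one category $\cZ(\cT)$.

For a flip from $\cT$ to $\cT'$, identify both $\cZ(\cT)$ and $\cZ(\cT')$ with $\per H(\cA)$ for a formal $\cA\subset\cT\cap\cT'$. By Lemmas \ref{lem:flip} and \ref{lem:rigid}, the resulting equivalence does not depend on $\cA$. Around each cycle of Theorem \ref{thm:flips} we may use a single $\cA$, so the composite is the identity. All the categories $\cZ(\cT)$ are thus canonically identified.

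The identification of $\per H(\cA)$ with this category does not depend on $\cT\supset\cA$, by the first part of Theorem \ref{thm:flips}. By that part and Lemma \ref{lem:flip}, neither does the object attached to a multi-arc depend on a triangulation that carries it.

A diffeomorphism $\phi$ gives an isomorphism $H(\cA)\to H(\phi\cA)$ that twists the grading by $\phi_*$. It respects every construction above, so it defines $\Phi_\phi$, compatibly with composition. The composition isomorphisms are coherent because isomorphisms between our bimodules are unique.

Faithfulness can be seen at $n=1$, where the corresponding fact for $\mathfrak{gl}(1|1)$ is the theorem of \cite{LOT2}. We have $H_1(\cA)=A(\cA)[x]$. Setting $x=0$ sends $T(\alpha)$ to $t(\alpha)$, because both are built by the same cones. If $\Phi_\phi$ is isomorphic to the identity, then $\phi$ fixes every arc up to isotopy by Theorem \ref{thm:HKK}. It also preserves the order of their ends. A formal system cuts $\Sigma$ into discs, so $\phi=1$.
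\end{proof}

\section{Hecke action and gluing}

In this section $H(\cA)=\bigoplus_nH_n(\cA)$, and we omit gradings. We use the following consequence of \eqref{eq:dots}. Suppose that an inclusion of flat models, possibly with some idle lines added, gives a functor between the categories $N$ that sends crossings to crossings and steps to products of steps. Then it extends to the algebras $H$, sending dots to dots.

\subsection{The bimodules $E$ and $F$}

Fix a marked interval $I$. In its half-plane, add a segment to the right of all the others, and glue it to a new half-plane. We get a formal system $\cA^+=\cA\cup\{\omega\}$ on a surface with one more marked interval. Define an $H(\cA)$-bimodule by
\[
E^{[m]}(\gamma,\gamma')=\Hom_{H(\cA^+)}(\gamma,\gamma'\omega^m),
\]
where $\omega^m$ means $m$ lines in the new band. Put $E=E^{[1]}$. The algebra $\NH_m$ acts on $\omega^m$, and so acts on $E^{[m]}$ by bimodule maps. Composition gives a map $E^m\to E^{[m]}$, in which the lines that have already arrived stay idle at the right of the band.

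\begin{prop}\label{prop:2rep}
The map $E^m\to E^{[m]}$ is an isomorphism. So $(E,x,\tau)$ is a $2$-representation of $\mathfrak{sl}_2^+$.
\end{prop}

\begin{proof}
For an end $p\in I$ of a line of $\gamma$, let $e_p$ be the diagram that moves this line from $p$ to $\omega$ and fixes the other lines. Make the band of $\omega$ very wide, and put the target lines at distances $L_1\gg\dots\gg L_m\gg1$. The $m$ strands then leave the old bands one after another, before any event among the remaining strands. So each diagram in $E^{[m]}$ is uniquely a product $e_{p_1}\cdots e_{p_m}D$ without defect, where $D$ is a diagram on $\cA$.

For $m=1$, this shows that $E(\gamma,-)$ is a direct sum of representable modules with generators $e_px^k$, where $x$ is the dot on $\omega$. Iterating gives a basis of $E^m$. By the case of general $m$, it maps to a basis of $E^{[m]}$.
\end{proof}

In the same way, we can add the segment on the left and put $\omega^m$ in the source. This gives a $2$-representation $(F,x,\tau)$.

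\subsection{Boundary sums}

Let $\cA_1$ and $\cA_2$ be formal systems on two surfaces, with chosen marked intervals $I_1$ and $I_2$. Their \emph{boundary sum} $\cA_1\natural\cA_2$ is formed by placing the segments of $I_1$ to the left of those of $I_2$ in a single half-plane. Let $E_1$ and $F_2$ be the bimodules of $I_1$ and $I_2$.

\begin{thm}\label{thm:glue}
The algebra $H(\cA_1\natural\cA_2)$ is the quotient of the tensor algebra
\[
T_{H(\cA_1)\otimes H(\cA_2)}\bigl(E_1\otimes F_2\bigr)
\]
by the images of $x\otimes1-1\otimes x$ in degree $1$ and of $\tau\otimes1-1\otimes\tau$ in degree $2$.
\end{thm}

A module over this algebra is a module over $H(\cA_1)\otimes H(\cA_2)$ with a gluing map that is equivariant for $x$ and $\tau$. These are the objects of Rouquier's tensor $2$-product, with one of the two actions transposed. The algebra $B$ of \cite[\S1.4]{McM} is defined by the same formula, and the theorem is the $\mathfrak{sl}_2$ counterpart of the gluing of algebras in \cite{MR}. Proposition \ref{prop:2rep} makes the glued algebra a $2$-representation again. We do not compare this action with Rouquier's unpublished $\mathcal A_\infty$ action.

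\begin{proof}
Insert a segment between those of $I_1$ and $I_2$, and glue it to a new half-plane. Call the new arc $\omega$. The algebra of this larger system contains $H(\cA_1\natural\cA_2)$ as the full subcategory of multi-arcs that avoid $\omega$. A vertical line in the band of $\omega$ separates the flat model, and morphisms supported on its two sides commute. So composition through $\omega^m$ defines an algebra map from the stated quotient, which is
\[
\bigoplus_mE_1^m\otimes_{\NH_m}F_2^m,
\]
to $H(\cA_1\natural\cA_2)$.

Call a diagram in $E_1^{[m]}$ \emph{ordered} if its $m$ exiting strands arrive in the order in which they started along $I_1$. Define ordered diagrams in $F_2^{[m]}$ similarly. If two exiting strands are adjacent at the target and are in the wrong order, then their crossing can be made the last event, as in Lemma \ref{lem:first}(2). So the $m$-th summand is spanned by the elements $e\,\tau_w\,p\,f$. Here $e$ and $f$ are ordered, $\tau_w$ is the diagram of a permutation $w\in S_m$, and $p$ is a monomial in the dots.

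Every diagram of $\cA_1\natural\cA_2$ is uniquely of the form $e*\tau_w*f$, and this product has no defect. To see this, make the band of $\omega$ very wide. The strands that traverse it then enter it near time $0$, leave it near time $1$, and cross each other only inside it. Our spanning set therefore maps to a basis, by the filtration by polynomial degree.
\end{proof}

\section{Comparison: quantum representations}

Let $\Sigma$ have genus $g\geq1$, one boundary circle and one marked interval. Let $\cA$ be the standard formal system of $2g$ arcs.

\subsection{Heisenberg homology}

For a representation $V$ of $\Heis$, put
\[
\mathbf H_n(V)=H_n^{BM}(C_n,C_n^-;V).
\]
The group $\Mod(\Sigma)$ acts semilinearly on $\mathbf H_n=\mathbf H_n(\Z[\Heis])$. Put $q=-\sigma\in\Z[\Heis]$. Let $m:\cA\to\Z_{\geq0}$ have sum $n$. The configurations with $m_\alpha$ points on each arc $\alpha$ form a product of simplices. This gives a class $\Delta_m\in\mathbf H_n$, well defined up to a unit.

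\begin{thm}[{\cite[Thm.~A]{BPS}}]\label{thm:BPS}
The classes $\Delta_m$ form a basis of $\mathbf H_n$ over $\Z[\Heis]$. For every $V$, the group $\mathbf H_n(V)$ is the corresponding direct sum of copies of $V$.
\end{thm}

For $n\leq1$ this is a computation of cellular homology. Now let $r\geq3$ be odd and $\zeta=e^{2\pi i/r}$. Let $V_\zeta$ be the complex Schr\"odinger representation of $\Heis$ used in \cite{DM}. It has dimension $r^g$, and $q$ acts on it by a primitive $r$-th root of unity. Its twist by a mapping class is isomorphic to $V_\zeta$, uniquely up to a scalar. So the semilinear action on $\mathbf H_n$ induces a projective action on $\mathbf H_n(V_\zeta)$.

\begin{thm}[{\cite{DM}}]\label{thm:DM}
The sum of the copies of $V_\zeta$ in $\bigoplus_n\mathbf H_n(V_\zeta)$ for which all $m_\alpha<r$ is a subrepresentation. It is isomorphic to Lyubashenko's projective representation of $\Mod(\Sigma)$ on $u_\zeta(\mathfrak{sl}_2)^{\otimes g}$.
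\end{thm}

\subsection{The Grothendieck group}

The $n$ tangent directions span a real vector bundle of rank $n$ on $X_n$. Its orientation character factors through $G$, and is $-1$ on both $h$ and $\sigma$. Twisting the projection $G\to\Heis$ by this character gives a ring isomorphism
\[
\Z[G]/(h+1)\cong\Z[\Heis],\qquad\sigma\mapsto q.
\]
Through it, grading shifts make $K_0(\cZ_n(\Sigma))$ a module over $\Z[\Heis]$.

A multi-arc $\gamma$ gives a cube $\gamma_1\times\dots\times\gamma_n$ in $C_n$, with boundary in $C_n^-$. Its tether orients this cube and lifts it to the Heisenberg cover. We obtain a class $\langle\gamma\rangle\in\mathbf H_n$. A change of tether multiplies $\langle\gamma\rangle$ and $[T(\gamma)]$ by the same unit.

\begin{thm}\label{thm:K0}
There is a $\Mod(\Sigma)$-equivariant isomorphism of $\Z[\Heis]$-modules
\[
\theta:K_0\bigl(\cZ_n(\Sigma)\bigr)\longrightarrow\mathbf H_n
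\]
that sends $[T(\gamma)]$ to $\langle\gamma\rangle$ for every multi-arc $\gamma$.
\end{thm}

\begin{proof}
Use the vertical line field of $\cA$ to place $H_n(\cA)$ in $\mu$-degree zero. Then $\cZ_n(\Sigma)$ is the bounded homotopy category of finitely generated projective modules graded by $\ker\mu$. The graded pieces of $H_n(\cA)$ are finite-dimensional. So $K_0$ is the free abelian group on the indecomposable graded projectives.

Let $\gamma_m$ be the multi-arc on $\cA$ with multiplicities $m$. Its endomorphisms with degree in $\langle\sigma\rangle$ form the algebra $\bigotimes_\alpha\NH_{m_\alpha}$. So there is an indecomposable projective $P_m$ with
\begin{equation}\label{eq:divided}
[T(\gamma_m)]=\prod_\alpha[m_\alpha]!\cdot[P_m].
\end{equation}
Suppose that $P_m$ is isomorphic to a shift of $P_{m'}$. The isomorphism and its inverse have nonnegative $1$-chains in $Q(\cA)$ whose sum is zero. So both chains vanish, $m=m'$, and the shift is a power of $\sigma$. It is trivial because the symmetric polynomials have no homogeneous units of nonzero degree. Thus the classes $[P_m]$ form a basis of $K_0$ over $\Z[\Heis]$.

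On the homological side we have the standard fusion rule (cf.\ \cite{Big,DM}):
\begin{equation}\label{eq:fusion}
\langle\gamma_m\rangle=\prod_\alpha[m_\alpha]!\cdot\Delta_m,
\end{equation}
after $\Delta_m$ is normalized by a unit. To obtain it, divide the cube on $k$ parallel arcs into $k!$ simplices by the order of the coordinates, and squeeze the arcs together. The simplex of $w\in S_k$ differs from the first by the sign of $w$ and by a braid of $\ell(w)$ half twists of equal sign. The sum of the coefficients is $[k]!$ up to a power of $q$.

Define $\theta[P_m]=\Delta_m$. This is an isomorphism by Theorem \ref{thm:BPS}. By \eqref{eq:divided} and \eqref{eq:fusion}, the formula $\theta[T(\gamma)]=\langle\gamma\rangle$ holds for $\gamma$ on $\cA$.

In the situation of \eqref{eq:triangle}, the product of the triangle with the cube of $\delta$ is a chain in $C_n$. Its boundary gives
\[
\langle\alpha\delta\rangle-\langle\beta\delta\rangle+\langle\varepsilon\delta\rangle=0.
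\]
The signs alternate because transport across a corner takes the boundary orientation of one side to the opposite of that of the next. The exact triangle gives the same relation in $K_0$. So the formula spreads from a formal system to any triangulation that contains it. Two triangulations related by a flip share a formal system, so the formula holds for all $\gamma$.

It follows that $\theta$ is equivariant on the classes $[T(\gamma_m)]$. The elements $[k]!$ are central, fixed by $\Mod(\Sigma)$, and not zero divisors. By \eqref{eq:divided}, $\theta$ is equivariant on the basis $[P_m]$.
\end{proof}

\subsection{Comparison}

\begin{cor}\label{cor:quantum}
Let $r\geq3$ be odd and $\zeta=e^{2\pi i/r}$. In
\[
\bigoplus_{n\geq0}V_\zeta\otimes_{\Z[\Heis]}K_0\bigl(\cZ_n(\Sigma)\bigr),
\]
the vectors $v\otimes[T(\gamma)]$ span a subrepresentation isomorphic to Lyubashenko's representation of $\Mod(\Sigma)$ for $u_\zeta(\mathfrak{sl}_2)$.
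\end{cor}

\begin{proof}
Every $T(\gamma)$ is an iterated cone of shifts of the objects $T(\gamma_m)$, so those objects give the same span. On $V_\zeta$, the element $[k]!$ is invertible for $k<r$ and zero for $k\geq r$. By \eqref{eq:fusion} and Theorem \ref{thm:K0}, the span is the subrepresentation of Theorem \ref{thm:DM}.
\end{proof}

\end{document}
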